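\documentclass[a4paper,leqno]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dn}{\partial_{\mathbf n}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\go}[1]{\rightsquigarrow_{#1}}

\title{Global exact controllability of the bilinear heat equation\\ on compact networks and manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The heat equation with one bilinear control is known to be locally controllable to its eigensolutions on networks whose spectrum satisfies a gap condition. We prove that, for a dense set of positive continuous potentials, it is globally and exactly controllable in arbitrarily small time on every compact network that branches and on every compact manifold of dimension at least two. A scalar $L^1$ control steers any sign-changing datum to any smooth state without zeros of infinite order, and to any nonzero free trajectory. On manifolds we obtain a complete description of the smooth reachable states. The class $L^1$ is optimal: with $L^p$ controls, $p>1$, the reachable set is meagre in every Sobolev space, whatever the bounded control operator. For potentials localized in a subregion, we compute the minimal time of global controllability to trajectories. Applications to star graphs, tadpole graphs and trigonometric potentials are given.
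\end{abstract}

\section{Introduction}

In many diffusive models one cannot add a source, and can only modify a reaction rate. The membrane conductance of a dendritic tree is an example on a network. If the spatial profile of the rate is fixed and only its intensity can be chosen, the model is
\begin{equation}\label{main}
\begin{cases}
\partial_t\psi(t)-\Delta\psi(t)+u(t)\mu\psi(t)=0,& t\in(0,T),\\
\psi(0)=\psi_0,
\end{cases}
\end{equation}
where $\mu$ is a bounded function on a network or a manifold $M$, and the real function $u$ is the control. The basic question is to describe the reachable set
$$\RR_T(\psi_0):=\{\psi(T)\ :\ u\in L^1(0,T)\}\subset X:=L^2(M,\R).$$

Two obstructions are classical. By the maximum principle, nonnegative states stay nonnegative. By the theorem of Ball, Marsden and Slemrod \cite{bms}, extended to $L^1$ controls in \cite{bcc}, the set $\RR_T(\psi_0)$ is meagre in $X$. For the Schr\"odinger equation the second obstruction disappears in smoother spaces \cite{bl}. For the heat equation, research has turned to two weaker properties.

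The first is exact controllability to the eigensolutions $e^{-\lambda_jt}\phi_j$, where $(\lambda_j,\phi_j)$ are the eigenpairs of $-\Delta$. Alabau-Boussouira, Cannarsa and Urbani \cite{acu} proved it locally under a uniform gap condition on $\sqrt{\lambda_j}$. Cannarsa, Duca and Urbani \cite{cdu}, whose paper is our starting point, extended it to networks with polynomially small gaps, such as stars and tadpoles with suitable algebraic ratios of lengths. Their semi-global results concern the first eigensolution, large times, and data that are not orthogonal to $\phi_1$. On the circle, Duca, Pozzoli and Urbani \cite{dpu} reached the ground state from positive data in small time, with five inputs.

The second is approximate controllability. On an interval, with controls depending on both $t$ and $x$, one can pass between states having the same changes of sign in the same order \cite{ck,cfk}. The extension to manifolds is proposed in \cite{cfk}. The results we know in higher dimension either keep the sign of the state at each point \cite{dpu}, or concern states that change sign across finitely many hyperplanes \cite{kha}.

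We show that, except on the interval and the circle, the nodal pattern of a sign-changing datum plays no role, and that the targets can be reached exactly and need not be trajectories. Let $d=\dim M$, $X^m=D((-\Delta)^m)$ and $X^\infty=\bigcap_mX^m$. A function has \emph{vanishing order at most $N$} if, at each point, one of its derivatives of order $0,\dots,N$ is nonzero. On a graph, this condition and the notion of a zero of infinite order are understood on each closed edge separately.

\begin{theorem}\label{thm-main}
Let $M$ be a compact connected graph with a vertex of degree at least three, or a compact connected Riemannian manifold of dimension $d\geq2$. There is a dense set of potentials $\mu$ in $\{\mu\in C(M):\mu>0\}$ for which the following holds, for all $T>0$ and all $\psi_0\in X\setminus\{0\}$.
\begin{itemize}
\item[(i)] If $\psi_0$ changes sign and $m\geq 4N+10d+13$, then $\RR_T(\psi_0)$ contains every $\psi_1\in X^m$ of vanishing order at most $N$.
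\item[(ii)] Let $\psi_0$ change sign and $\psi_1\in X^\infty$. On a manifold, $\psi_1\in\RR_T(\psi_0)$ if and only if $\psi_1$ has no zero of infinite order. On a graph this condition is sufficient, and a reachable $\psi_1$ with such a zero inside an edge vanishes on that edge.
\item[(iii)] Let $\psi_0\geq0$ and $\psi_1\in X^\infty$. Then $\psi_1\in\RR_T(\psi_0)$ if and only if $\psi_1\geq c\phi_1$ for some $c>0$.
\end{itemize}
\end{theorem}

No assumption is made on the spectrum or on the lengths of the edges. On a closed manifold, (i) and Sard's theorem show that $\RR_T(\psi_0)$ contains an open dense subset of $H^{2m}(M)$ for $m\geq10d+17$.

Our second result concerns potentials supported in a \emph{control region} $\omega$ (see Section \ref{sec-setting}). This can be $M$ itself, a small ball of a manifold, or a small neighborhood of the center of a star. Let $w$ solve the heat equation in $M\setminus\overline\omega$, with initial datum $\psi_0$, with $w=0$ on $\partial\omega$, and with the original conditions on the rest of the boundary. We extend $w$ by zero, and write $\dn w$ for its derivative on $\partial\omega$ in the normal direction leaving $\omega$. Set $T_\pm=0$ if $\pm\psi_0>0$ on a subset of $\omega$ of positive measure. Otherwise, set
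$$T_\pm:=\inf\{t>0\ :\ \pm\dn w(t,x)>0\text{ for some }x\in\partial\omega\},\qquad\inf\emptyset=+\infty.$$
Thus $T_*(\psi_0):=\max\{T_+,T_-\}$ is the time needed for both signs to arrive in $\omega$. It is zero when $\psi_0$ changes sign in $\omega$.

\begin{theorem}\label{thm-traj}
Let $M$ be as in Theorem \ref{thm-main} and let $\omega$ be a control region. There is a dense set of potentials $\mu$ in $\{\mu\in C(\overline\omega):\mu>0\}$, extended by zero, such that for all $\psi_0\in X$ and $T>0$ the following are equivalent:
\begin{itemize}
\item[(a)] $T>T_*(\psi_0)$;
\item[(b)] $\RR_T(\psi_0)$ is dense in $X$;
\item[(c)] $\RR_T(\psi_0)$ contains $e^{T\Delta}\bar\psi_0$ for every $\bar\psi_0\in X\setminus\{0\}$.
\end{itemize}
If $T\leq T_*(\psi_0)$, then (b) and (c) fail for every bounded potential supported in $\overline\omega$.
\end{theorem}

In particular, on every branching network, every sign-changing datum can be steered to every eigensolution in any time. Our controls are piecewise constant on compact subsets of $[0,T)$ and integrable up to $T$, whereas \cite{acu,cdu} use $L^2$ controls. For Theorem \ref{thm-main} this difference cannot be avoided.

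\begin{theorem}\label{thm-neg}
Let $p>1$, and replace the multiplication by $\mu$ in \eqref{main} with any bounded operator $B$ on $X$. Then, for every $m\in\N\cup\{\infty\}$, the set
$$\{\psi(T)\ :\ T>0,\ \psi_0\in X,\ u\in L^p(0,T)\}\cap X^m$$
is meagre in $X^m$.
\end{theorem}

So, for $p>1$, the obstruction of \cite{bms} persists in all Sobolev spaces, even in those that $B$ does not preserve. It can be circumvented only at $p=1$.

The potentials of Theorems \ref{thm-main} and \ref{thm-traj} are constructed for the purpose and are only known to be continuous. On a closed manifold, \cite{bcc} shows that Theorem \ref{thm-main} cannot hold with a smooth potential. We do not address whether $L^2$ controls suffice in Theorem \ref{thm-traj}(c). Global approximate controllability, on the other hand, also holds with explicit trigonometric potentials and piecewise constant controls (Theorem \ref{thm-trig}).

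The positive results rest on two ideas. First, strong absorption cuts the state into small packets of constant sign, which can be moved independently as long as they do not collide. They can be permuted when $M$ branches or $d\geq2$. Second, a single function $\mu$ can store infinitely many multipliers, each at its own spatial frequency, and a pulse of suitable duration selects one of them. The $L^1$ norm of this pulse does not depend on the frequency. The frequencies can therefore be separated as much as we wish, at no cost.

Several tools are borrowed. Instantaneous multiplication by large controls is used in \cite{ck,cfk}. Conjugating a short free evolution by two opposite impulses comes from \cite{dn,dpu}, and the successive addition of oscillations is in the spirit of Nash \cite{nash}. The iterations in time follow Lebeau and Robbiano \cite{lr} and \cite{acu}; see also \cite{mar}. The entropy and the Kolmogorov widths of reachable sets, which underlie Theorem \ref{thm-neg}, are studied in \cite{shi,zfb}.

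The plan is the following.
\begin{itemize}
\item Section \ref{sec-prel} fixes the setting and collects the spectral estimates.
\item Section \ref{sec-abs} establishes global approximate controllability and then proves the three theorems.
\item Section \ref{sec-appl} treats star graphs, tadpole graphs and trigonometric potentials.
\item The appendices contain an uncertainty inequality and the construction of $\mu$.
\end{itemize}

\section{Preliminaries}\label{sec-prel}

\subsection{Graphs, manifolds and control regions}\label{sec-setting}

Throughout the paper, $M$ is of one of two types.
\begin{itemize}
\item[($\mathcal G$)] A compact connected metric graph with a vertex of degree at least three, loops being counted twice. Here $d=1$ and $\partial M$ is the set of external vertices. We impose continuity and the Kirchhoff condition at internal vertices, and the Dirichlet or the Neumann condition at each external vertex.
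\item[($\mathcal M$)] A smooth compact connected Riemannian manifold of dimension $d\geq2$. If $\partial M\neq\emptyset$, we impose the Dirichlet or the Neumann condition.
\end{itemize}
A \emph{cell} is a closed edge in case ($\mathcal G$), and the whole of $M$ in case ($\mathcal M$).

A \emph{control region} is either $M$, or a nonempty connected open set $\omega$, equal to the interior of its closure, with the following properties. In case ($\mathcal G$), it contains a vertex of degree at least three and meets every edge, and $\partial\omega$ contains no vertex. In case ($\mathcal M$), $\partial\omega$ is smooth and $\overline\omega\cap\partial M=\emptyset$. We set $\omega^\circ=\omega\setminus\partial M$. Functions on $\omega$ are extended by zero, and bounded functions are identified with multiplication operators. We write $\|\cdot\|$ for the norm of $X$ and for the operator norm.

For $u\in L^1(0,T)$ and $B=\mu$, or any bounded operator $B$, the mild solution of \eqref{main} belongs to $C([0,T];X)$. It is $\psi(t)=P_u(t)\psi_0$, where
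\begin{equation}\label{dyson}
P_u(t)=\sum_{l\geq0}(-1)^l\int_{0<t_1<\dots<t_l<t}u(t_1)\cdots u(t_l)\,e^{(t-t_l)\Delta}Be^{(t_l-t_{l-1})\Delta}\cdots Be^{t_1\Delta}\,dt_1\dots dt_l.
\end{equation}
Hence $\|P_u(t)\|\leq e^{\|B\|\|u\|_{L^1}}$, and $P_u(t)$ is norm continuous in $(u,B)$. We write $P^\mu_u$ when the potential has to be specified. The same series shows that, for $V\in L^\infty(M)$,
\begin{equation}\label{impulse}
e^{\delta\Delta-V}\to e^{-V}\quad\text{strongly as }\delta\to0^+.
\end{equation}

\subsection{Some spectral properties}

Let $0\leq\lambda_1<\lambda_2\leq\dots$ be the eigenvalues of $-\Delta$ and $\{\phi_k\}$ an orthonormal basis of eigenfunctions. We take $\phi_1>0$ away from the Dirichlet boundary, on which its normal derivative does not vanish. Let $\Pi_\Lambda$ be the orthogonal projection onto $E_\Lambda:=\operatorname{span}\{\phi_k:\lambda_k\leq\Lambda\}$. Weyl's law gives $\lambda_k\asymp k^{2/d}$ for $k\geq2$. Moreover, $X^m$ embeds into $C^N$ on each cell if $2m>N+d/2$. In particular, for $\Lambda\geq1$,
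\begin{equation}\label{weyl}
\dim E_\Lambda\leq C\Lambda^{d/2},\qquad \|f\|_\infty\leq C\Lambda^d\|f\|,\quad\forall\,f\in E_\Lambda.
\end{equation}

\begin{lemma}\label{lem-spec}
Let $O$ be a nonempty open subset of a cell $\Gamma$. There exists $C>0$ such that
\begin{equation}\label{spec}
\|f\|_{L^\infty(\Gamma)}\leq e^{C\sqrt\Lambda}\|f\|_{L^2(O)},\qquad\forall\,\Lambda\geq1,\ f\in E_\Lambda.
\end{equation}
Moreover, if $f\in X$ and $e^{t\Delta}f=0$ on $O$ for one $t>0$, then $e^{s\Delta}f=0$ on $\Gamma$ for all $s>0$.
\end{lemma}

\begin{proof}
On a manifold, \eqref{spec} is the spectral inequality of \cite{lr,jl} combined with \eqref{weyl}; see \cite{bm} for both boundary conditions. On an edge, $f$ is a combination of $n\leq C\sqrt\Lambda$ exponentials $e^{i\xi x}$ with real $\xi$. The Tur\'an--Nazarov inequality \cite{naz} states that $\sup_\Gamma|f|\leq(C|\Gamma|/|E|)^{n-1}\sup_E|f|$ for measurable $E\subset\Gamma$. We apply it to $E=\{x\in O:|f(x)|^2\leq2\|f\|^2_{L^2(O)}/|O|\}$, whose measure is at least $|O|/2$.

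If $e^{t\Delta}f=0$ on $O$, then \eqref{spec} gives $\|\Pi_\Lambda e^{t\Delta}f\|_{L^\infty(\Gamma)}\leq e^{C\sqrt\Lambda-t\Lambda}\|f\|\to0$. So $\Delta^je^{t\Delta}f=0$ on $\Gamma$ for all $j\geq0$, and we conclude by analyticity in time.
\end{proof}

When the observation is weighted by a function of finite vanishing order, the loss is only polynomial.

\begin{prop}\label{prop-unc}
Let $\psi_1$ be of class $C^{N+1}$ on each cell, with vanishing order at most $N$. There exists $C>0$ such that every $y$ close enough to $\psi_1$ in $C^{N+1}$ satisfies
$$\|f\|\leq C\Lambda^{N/2}\|yf\|,\qquad\forall\,\Lambda\geq1,\ f\in E_\Lambda.$$
\end{prop}

\begin{proof}
This is proved in Appendix \ref{app-unc}.
\end{proof}

\section{Abstract controllability results}\label{sec-abs}

\subsection{Global approximate controllability}

In this subsection we allow several inputs: the term $u(t)\mu$ in \eqref{main} may be replaced by a finite sum $\sum_iu_i(t)\mu_i$ with $\mu_i\in L^\infty(\omega)$.

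For $t\geq0$, we write $\psi\go{t}\psi'$ if there are times $t_n\to t$ and step controls $u_n$ such that $P_{u_n}(t_n)\psi\to\psi'$ in $X$. For fixed $\psi$, the set of such pairs $(t,\psi')$ is closed. Since each propagator is bounded, $\psi\go{t}\psi'\go{s}\psi''$ implies $\psi\go{t+s}\psi''$. Extending the controls by zero, we also see that
\begin{equation}\label{wait}
\psi\go{t}\psi',\quad t<T\qquad\Longrightarrow\qquad e^{(T-t)\Delta}\psi'\in\overline{\RR_T(\psi)}.
\end{equation}
We call the system \emph{saturating on $\omega$} if $\psi\go{0}e^g\psi$ for all $\psi\in X$ and $g\in L^\infty(\omega)$.

\begin{theorem}\label{thm-approx}
Let $\omega$ be a control region, $\psi_0\in X$ and $T>0$. If $T\leq T_*(\psi_0)$, then $\RR_T(\psi_0)$ is not dense in $X$. If $T>T_*(\psi_0)$ and the system is saturating on $\omega$, then it is dense.
\end{theorem}

A saturating system can perform two elementary operations.

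\emph{Multiplication.} If $a\geq0$ is measurable, $a=1$ outside $\omega$ and $a\psi\in X$, then $\psi\go{0}a\psi$. Indeed, one truncates $a$ between $1/k$ and $k$ and lets $k\to\infty$.

\emph{Absorption.} Let $Z\subset\overline\omega$ be closed. Trotter's formula gives $\psi\go{t}e^{t(\Delta-k\one_Z)}\psi$ for all $k$. By monotone convergence of quadratic forms \cite{sim}, these states converge as $k\to\infty$ to a limit $S_Z(t)\psi$. Here $S_Z(t)$ is the restriction to $M\setminus Z$, followed by the semigroup of the form $\int|\nabla f|^2$ restricted to the functions that vanish a.e.\ on $Z$. Therefore
$$\psi\go{t}S_Z(t)\psi,\qquad \lim_{t\to0^+}S_Z(t)\psi=\one_{M\setminus Z}\psi.$$
Suppose that an open ball $D\subset M\setminus Z$ lies at positive distance from the rest of $M\setminus Z$. Then the form splits, so $S_Z(t)$ commutes with $\one_D$. As $D$ is connected, the strong maximum principle shows that $S_Z(t)\psi>0$ on $D$ whenever $\one_D\psi$ is nonnegative and nonzero. On a graph, this remains true when $D$ contains vertices, by Hopf's lemma and the Kirchhoff condition.

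\begin{lemma}\label{lem-ball}
Let the system be saturating on $\omega$, let $D$ be an open ball with $\overline D\subset\omega^\circ$, and let $\sigma=\pm1$. Let $\psi,\psi'\in X$ agree outside $D$. If $\sigma\psi\geq0$ and $\sigma\psi'\geq0$ on $D$, and $\one_D\psi\neq0$, then $\psi\go{0}\psi'$.
\end{lemma}

\begin{proof}
Let $Z=\{x\notin D:\operatorname{dist}(x,D)\leq r\}$ with $r$ small. For $t>0$ we have $\sigma S_Z(t)\psi>0$ on $D$. Absorption followed by a multiplication on $D$ gives
$$\psi\go{t}\one_D\psi'+S_Z(t)(\one_{M\setminus D}\psi).$$
Let $t\to0$ and then $r\to0$. Since $\partial D$ has measure zero, the right-hand side tends to $\psi'$.
\end{proof}

The next lemma is where the branching of $M$, or its dimension, is used. It is well known (see \cite{abr} for graphs).

\begin{lemma}\label{lem-conf}
For every $n$, the set of $n$-tuples of distinct points of $\omega^\circ$ is connected.
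\end{lemma}

\begin{proof}
If $d\geq2$, removing finitely many points does not disconnect $\omega^\circ$, so the points can be moved one at a time.

On a graph, fix a vertex $v\in\omega$ of degree at least three. Take two configurations; after a small move, neither contains $v$. Choose three short segments issuing from $v$, called arms, that avoid both configurations. We bring the points of a configuration into the arms one by one, in order of increasing distance from $v$ within $\omega^\circ$. A shortest path from the current point to $v$ meets none of the points still waiting, and it uses at most one arm. It is thus free once the points already brought in have been moved to another arm.

It remains to line up the points in the third arm in a prescribed order. Put them all in the first arm. Shuttle them between the first two arms until the required point is next to $v$, move that point to the third arm, and repeat.
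\end{proof}

\begin{prop}\label{prop-packets}
Let the system be saturating on $\omega$, $\psi\in X$ and $h\in L^2(\omega)$. Assume that each sign taken by $h$ on a set of positive measure is also taken by $\psi$ on a subset of $\omega$ of positive measure. Then $\psi\go{0}\one_{M\setminus\omega}\psi+h$.
\end{prop}

\begin{proof}
By Vitali's covering theorem and closedness, we may assume $h=\sum_{i=1}^n\sigma_ic_i\one_{D_i}$. Here the $D_i$ are balls with disjoint closures in $\omega^\circ$, $c_i>0$, and each sign $\sigma_i$ is taken by $\psi$ in $\omega$.

Let $\mathbf x=(x_1,\dots,x_n)$ consist of distinct points of $\omega^\circ$. Call $r>0$ admissible if the closed balls $\overline B(x_i,r)$ are disjoint and contained in $\omega^\circ$, and set
$$\Psi(\mathbf x,r)=\one_{M\setminus\omega}\psi+\sum_{i=1}^n\sigma_i\one_{B(x_i,r)}.$$
Suppose that $\overline B(x_i',r')\subset B(x_i,r)$ for all $i$. Lemma \ref{lem-ball}, applied in each $B(x_i,r)$, gives
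$$\Psi(\mathbf x,r)\go{0}\Psi(\mathbf x',r')\go{0}\Psi(\mathbf x,r).$$
So the property $\psi\go{0}\Psi(\mathbf x,r)$ does not depend on the admissible $r$, and the set of configurations that have it is open and closed.

This set is not empty. Indeed, choose distinct points $x_i\in\omega^\circ$ such that $x_i$ is a density point of $\{\sigma_i\psi>0\}$. Multiply $\psi$ in $\omega$ by the indicator function of $\bigcup_i(B(x_i,r)\cap\{\sigma_i\psi>0\})$, and apply Lemma \ref{lem-ball} in each ball.

By Lemma \ref{lem-conf}, the set contains the configuration formed by the centers of the $D_i$. A last application of Lemma \ref{lem-ball} in each $D_i$ ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-approx}]
\emph{The case $T\leq T_*$.} By symmetry, assume $T\leq T_-$. Then $\psi_0\geq0$ on $\omega$ and $\dn w\geq0$ on $(0,T)\times\partial\omega$. Take a step control and $0\leq f\in X$. Let $q\geq0$ solve the backward adjoint equation with $q(T)=f$. The potentials vanish outside $\overline\omega$, so Green's formula gives
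$$\frac{d}{dt}\la w,q\ra=-\int_{\partial\omega}q\,\dn w\leq0.$$
Hence $\la w(T),f\ra\leq\la w(0),q(0)\ra\leq\la\psi_0,q(0)\ra=\la\psi(T),f\ra$. This means that $\psi(T)\geq w(T)$. By continuity, this inequality holds for all $L^1$ controls, so $\RR_T(\psi_0)$ is not dense.

\emph{The case $T>T_*$.} We claim that $\psi_0\go{t}\psi'$ for some $t<T$ and some $\psi'$ that changes sign in $\omega$. Choose times $t_\pm<T$ as follows. If $\pm\psi_0>0$ on a subset of $\omega$ of positive measure, take $t_\pm=0$. Otherwise, take $t_\pm>0$ and $x_\pm\in\partial\omega$ with $\pm\dn w(t_\pm,x_\pm)>0$. By symmetry we assume $t_+\leq t_-$. If $t_-=0$ the claim holds with $\psi'=\psi_0$, so let $t_->0$.

Let $f$ be bounded and equal to $w(s)$ near a point $x\in\partial\omega$, where $s>0$. The short-time Gaussian asymptotics of the heat kernel give
\begin{equation}\label{flux}
(e^{\delta\Delta}f)(x)=\sqrt{\delta/\pi}\;\dn w(s,x)+o(\sqrt\delta),\qquad\delta\to0^+.
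\end{equation}
Fix a ball $D$ with $\overline D\subset\omega^\circ$. We first show that $\psi_0\go{t_+}w(t_+)+\one_D$. If $t_+=0$, this is Proposition \ref{prop-packets}. If $t_+>0$, absorption on $\overline\omega$ gives $\psi_0\go{t_+}w(t_+)$. By \eqref{flux}, for small $\delta$ the function $e^{\delta\Delta}w(t_+)$ is positive near $x_+$, hence on an open subset of $\omega$. Proposition \ref{prop-packets} yields
$$\psi_0\go{t_++\delta}\one_{M\setminus\omega}e^{\delta\Delta}w(t_+)+\one_D,$$
and we let $\delta\to0$.

Next, absorption on $\overline\omega\setminus D$ gives $\psi_0\go{t_-}w(t_-)+h_0$, where $h_0$ is bounded, positive on $D$ and zero elsewhere. For small $\delta$, the state $\psi'=e^{\delta\Delta}(w(t_-)+h_0)$ has positive integral over $D$, and is negative near $x_-$ by \eqref{flux}. This proves the claim, with $t=t_-+\delta$.

By Proposition \ref{prop-packets} and \eqref{wait}, the closure of $\RR_T(\psi_0)$ contains $e^{(T-t)\Delta}(\psi'+h)$ for all $h\in L^2(\omega)$. If $f$ is orthogonal to $e^{(T-t)\Delta}L^2(\omega)$, then $e^{(T-t)\Delta}f=0$ on $\omega$. As $\omega$ meets every cell, Lemma \ref{lem-spec} gives $f=0$. So these states are dense.
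\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}

We return to a single input. For each cell $\Gamma$, fix a nonzero continuous function $\chi_\Gamma\geq0$ supported in $\omega^\circ$ and in the interior of $\Gamma$. Define
$$F_\Lambda:=\operatorname{span}\{\one_\omega f\tilde f,\ \chi_\Gamma f\tilde f\ :\ f,\tilde f\in E_\Lambda,\ \Gamma\text{ a cell}\}\subset C(\overline\omega).$$
By \eqref{weyl}, $\dim F_\Lambda\leq C\Lambda^d$. The following proposition provides the potentials of Theorems \ref{thm-main} and \ref{thm-traj}. It realizes all the multipliers $e^g$, $g\in F_\Lambda$, with exponential accuracy and polynomial cost.

\begin{prop}\label{prop-mu}
There is a dense set of $\mu$ in $\{\mu\in C(\overline\omega):\mu>0\}$ with the following property. There exists $C>0$ such that, for all $\Lambda\in\N^*$, $\tau\geq e^{-\Lambda}$ and $g\in F_\Lambda$ with $\|g\|_\infty\leq1$, some step control $u$ satisfies
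\begin{equation}\label{simul}
\|P_u(\tau)-e^{\tau\Delta}e^g\|\leq Ce^{-\Lambda},\qquad\|u\|_{L^1(0,\tau)}\leq C\Lambda^{2d+3}\|g\|_\infty^{1/2}.
\end{equation}
\end{prop}

\begin{proof}
This is proved in Appendix \ref{app-mu}.
\end{proof}

In this subsection and the next, $\mu$ is such a potential.

\begin{lemma}\label{lem-sat}
System \eqref{main} is saturating on $\omega$.
\end{lemma}

\begin{proof}
Consider the set of $g\in L^\infty(\omega)$ such that $\psi\go{0}e^g\psi$ for all $\psi$. It is closed under sums and under bounded a.e.\ convergence. Taking $\tau=e^{-\Lambda}$ and $\Lambda\to\infty$ in \eqref{simul}, we see that it contains the unit ball of each $F_{\Lambda_0}$, hence all of $F_{\Lambda_0}$. It thus contains $\one_\omega\phi_1f$ for $f\in X^\infty$. These functions include the restrictions to $\omega$ of all smooth functions supported away from $\partial M$ and from the vertices. So the set is $L^\infty(\omega)$.
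\end{proof}

\begin{lemma}\label{lem-corr}
Let $\Lambda,\tau,g,u$ be as in Proposition \ref{prop-mu}. If $y,z\in X$ and $\Pi_\Lambda(z+gy)=0$, then
$$\|P_u(\tau)(y+z)-e^{\tau\Delta}y\|\leq\big(e^{-\Lambda\tau}+2\|g\|_\infty\big)\big(\|z\|+\|gy\|\big)+Ce^{-\Lambda}\|y+z\|.$$
\end{lemma}

\begin{proof}
Write $e^g(y+z)-y=(z+gy)+(e^g-1-g)y+(e^g-1)z$. The semigroup reduces the norm of the first term by the factor $e^{-\Lambda\tau}$. For the others, use $|e^g-1-g|\leq g^2$ and $|e^g-1|\leq2|g|$.
\end{proof}

\begin{lemma}\label{lem-glue}
Let $t_n\uparrow T$, $y_n\to\psi_1$ in $X$, $0<\eps_n\to0$ and $\sum_nc_n<\infty$. Assume that, for $n\geq n_0$, every state within $\eps_n$ of $y_n$ can be steered in time $t_{n+1}-t_n$ to within $\eps_{n+1}$ of $y_{n+1}$, with $\|u\|_{L^1}\leq c_n$. If $y_n\in\overline{\RR_{t_n}(\psi_0)}$ for some $n\geq n_0$, then $\psi_1\in\RR_T(\psi_0)$.
\end{lemma}

\begin{proof}
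The concatenation of the controls belongs to $L^1(0,T)$. The solution is then continuous on $[0,T]$, so $\psi(T)=\lim\psi(t_n)=\psi_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Here $\omega=M$.

\emph{Proof of (i).} For large $n$, set
$$t_n=T-2^{-n},\qquad\tau_n=2^{-n-1},\qquad\Lambda=4^n,\qquad\eps_n=2^{-nm}=\Lambda^{-m/2},$$
$$y_n=\sum_{\lambda_k\leq2^n}e^{2^{-n}\lambda_k}\la\psi_1,\phi_k\ra\phi_k.$$
By dominated convergence, $y_n\to\psi_1$ in $X^m$, hence in $C^{N+1}$. Moreover,
\begin{equation}\label{defect}
\|e^{\tau_n\Delta}y_n-y_{n+1}\|\leq e\,\|(1-\Pi_{2^n})\psi_1\|=o(\eps_n).
\end{equation}
By Proposition \ref{prop-unc}, the symmetric operator $f\mapsto\Pi_\Lambda(y_n^2f)$ on $E_\Lambda$ has an inverse of norm at most $C\Lambda^N$. Given $z$ with $\|z\|\leq\eps_n$, solve $\Pi_\Lambda(y_n^2f)=-\Pi_\Lambda z$ and put $g=y_nf$. Then $g\in F_\Lambda$, $\Pi_\Lambda(z+gy_n)=0$, and \eqref{weyl} gives
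$$\|g\|_\infty\leq C\Lambda^{N+d}\eps_n\leq1.$$
By Lemma \ref{lem-corr} and \eqref{defect}, the corresponding control satisfies
$$\|P_u(\tau_n)(y_n+z)-y_{n+1}\|\leq C\big(e^{-2^{n-1}}+\Lambda^{N+d}\eps_n\big)\Lambda^{N+d}\eps_n+Ce^{-\Lambda}+o(\eps_n).$$
Since $m/2>2N+2d$, the right-hand side is $o(\eps_n)$. It is thus at most $\eps_{n+1}$ for large $n$, uniformly in $z$. The cost is
$$\|u\|_{L^1}\leq C\Lambda^{2d+3+(N+d)/2-m/4}\leq C\Lambda^{-1/4}=C2^{-n/2},$$
which is summable. Finally, $T_*(\psi_0)=0$, so $\RR_{t_n}(\psi_0)$ is dense by Lemma \ref{lem-sat} and Theorem \ref{thm-approx}. Lemma \ref{lem-glue} gives $\psi_1\in\RR_T(\psi_0)$.

\emph{Proof of (ii).} By compactness, a smooth function without zeros of infinite order has vanishing order at most $N$ for some $N$. So sufficiency follows from (i).

For the converse we use a theorem of Koch and Tataru \cite[Theorem 2]{kt}. Consider a weak solution, near $x_0\in\R^d$ and for $t\leq T$, of
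$$\partial_t\psi=\partial_k(a^{kl}\partial_l\psi)+W\cdot\nabla\psi+V\psi,$$
where $(a^{kl})$ is Lipschitz and elliptic, $W$ is bounded, and $V$ is small in $L^1_tL^\infty_x$. The theorem states that if $\psi(T,\cdot)$ vanishes to infinite order at $x_0$, then it vanishes near $x_0$. This applies to \eqref{main} at interior points of a cell, on a short interval $(T-s,T)$. It also applies at boundary points of a manifold, after odd or even reflection in boundary normal coordinates. The set of zeros of infinite order of a reachable $\psi_1\in X^\infty$ is therefore open and closed, in each open edge or in the manifold. This proves the assertion on graphs.

On a manifold, it remains to exclude $\psi_1=0$. Subdividing $(0,T)$, it suffices to prove that $P_u(s)$ is injective when $\|\mu\|_\infty\|u\|_{L^1(0,s)}\leq1/2$. Let $\psi(s)=0$ and $A_\Lambda=\sup_{t\leq s}e^{\Lambda t}\|\psi(t)\|$. Apply Duhamel's formula to $(1-\Pi_\Lambda)\psi$ forward from $0$, and to $\Pi_\Lambda\psi$ backward from $s$. This gives $A_\Lambda\leq\|(1-\Pi_\Lambda)\psi(0)\|+A_\Lambda/2$. Hence $\|\psi(0)\|\leq2\|(1-\Pi_\Lambda)\psi(0)\|$, which tends to $0$ as $\Lambda\to\infty$.

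\emph{Proof of (iii).} The comparison principle, the strong maximum principle and Hopf's lemma give
$$\psi(T)\geq e^{-\|\mu\|_\infty\|u\|_{L^1}}e^{T\Delta}\psi_0\geq c\phi_1.$$
Conversely, if $\psi_1\geq c\phi_1$, then $\psi_1$ has vanishing order at most $1$, and the iteration of (i) applies. The $y_n$ satisfy the boundary conditions and converge to $\psi_1$ in $C^1$, so $y_n\geq0$ for large $n$. For $t<t_n$, Proposition \ref{prop-packets} gives $\psi_0\go{t}e^{t\Delta}\psi_0\go{0}y_n$. Using \eqref{wait} and letting $t\uparrow t_n$, we get $y_n\in\overline{\RR_{t_n}(\psi_0)}$. We conclude by Lemma \ref{lem-glue}.
\end{proof}

\subsection{Proof of Theorem \ref{thm-traj}}

Theorem \ref{thm-approx} and Lemma \ref{lem-sat} show that (a) and (b) are equivalent. Since $e^{T\Delta}$ has dense range, (c) implies (b). The last assertion follows from Theorem \ref{thm-approx} as well. It remains to prove that (a) implies (c).

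Let $\bar\psi(t)=e^{t\Delta}\bar\psi_0$. We call a cell \emph{silent} if $\bar\psi(t)$ vanishes on it for all $t>0$, and \emph{active} otherwise. There is at least one active cell, and silent cells occur only on graphs. A multiplicative control has no first-order effect on a silent cell. For this reason, we shall follow $\bar\psi$ plus a small multiple of $\phi_1$.

\begin{lemma}\label{lem-moment}
There exist $\delta,C,\Lambda_0>0$ with the following property. Let $\Gamma$ be a cell. If $\Gamma$ is active, let $q=\bar\psi(t)+\rho\phi_1$ with $|t-T|+|\rho|\leq\delta$. If $\Gamma$ is silent, let $q=\phi_1$. Then, for $\Lambda\geq\Lambda_0$ and $\zeta\in L^2(\Gamma)$, there is $g\in F_\Lambda$ supported in $\Gamma$ such that
$$\Pi_\Lambda(gq)=\Pi_\Lambda\zeta,\qquad\|g\|_\infty\leq e^{C\sqrt\Lambda}\|\zeta\|.$$
\end{lemma}

\begin{proof}
If $\Gamma$ is active, Lemma \ref{lem-spec} shows that $\chi_\Gamma\bar\psi(T)\not\equiv0$. So in both cases, for small $\delta$, we have $\chi_\Gamma q^2\geq c>0$ on a fixed open subset of $\Gamma$. We also have $\|q\|_\infty\leq C$ and $\|q-\Pi_\Lambda q\|_\infty\leq Ce^{-T\Lambda/2}$. Consider the bilinear form
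$$b(f,\tilde f)=\int_\Gamma\chi_\Gamma\,q\,(\Pi_\Lambda q)\,f\tilde f$$
on the space of restrictions to $\Gamma$ of elements of $E_\Lambda$. By \eqref{spec}, for large $\Lambda$,
$$b(f,f)\geq\big(ce^{-2C\sqrt\Lambda}-Ce^{-T\Lambda/2}\big)\|f\|^2_{L^\infty(\Gamma)}\geq e^{-3C\sqrt\Lambda}\|f\|_{L^\infty(\Gamma)}^2.$$
Solve $b(f,\cdot)=\la\zeta,\cdot\ra$ and take $g=\chi_\Gamma(\Pi_\Lambda q)f$.
\end{proof}

\begin{proof}[Proof that (a) implies (c)]
For large $n$, set
$$t_n=T-\tfrac1n,\qquad\tau_n=t_{n+1}-t_n,\qquad\Lambda=n^7,\qquad\eps_n=e^{-3n^4},\qquad y_n=\bar\psi(t_n)+\rho_n\phi_1.$$
Here $\rho_n=e^{-2n^4}$ if there is a silent cell, and $\rho_n=0$ otherwise. Note that $\Lambda\tau_n\geq n^5/2$ and $\sqrt\Lambda=o(n^4)$. We write $a\lesssim b$ for $a\leq e^{o(n^4)}b$, uniformly in the state. We start at time $t_n$ from $y_n+z$, with $\|z\|\leq\eps_n$.

\emph{Step 1: removing $z$.} In each cell, apply Lemma \ref{lem-moment} with $\zeta=-\one_\Gamma z$, taking $q=y_n$ on active cells. Denote the results by $g_\Gamma$ and set
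$$g=\sum_{\Gamma\text{ active}}g_\Gamma+\sum_{\Gamma\text{ silent}}\rho_n^{-1}g_\Gamma.$$
Since $y_n=\rho_n\phi_1$ on silent cells, we have
$$\Pi_\Lambda(z+gy_n)=0,\qquad\|gy_n\|\lesssim e^{-3n^4},\qquad\|g\|_\infty\lesssim e^{-n^4}.$$
By Lemma \ref{lem-corr}, in time $\tau_n/2$ we reach $e^{\tau_n\Delta/2}y_n$ with an error $\lesssim e^{-4n^4}$. The cost is $\lesssim e^{-n^4/2}$. Free evolution up to $t_{n+1}$ would then lead, with the same error, to
$$e^{\tau_n\Delta}y_n=y_{n+1}-\alpha\phi_1,\qquad\alpha:=\rho_{n+1}-e^{-\lambda_1\tau_n}\rho_n,\qquad|\alpha|\leq\rho_n.$$
If there is no silent cell, then $\alpha=0$ and the next step is skipped.

\emph{Step 2: adding $\alpha\phi_1$.} Now $M$ is a graph, so $K:=\dim E_\Lambda\leq Cn^{7/2}$. Let $h=\tau_n/(4K)$ and
$$p(\xi)=\prod_{k=2}^K\frac{\xi-e^{-h\lambda_k}}{e^{-h\lambda_1}-e^{-h\lambda_k}}=\sum_{i=0}^{K-1}p_i\xi^i.$$
Then $p(e^{h\Delta})\Pi_\Lambda=\la\cdot,\phi_1\ra\phi_1$. Since $\lambda_2>\lambda_1$, each denominator is at least $ch$. Hence $\sum_i|p_i|\leq(C/h)^K\lesssim1$.

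Fix an active cell $\Gamma$, and set
$$\gamma=\frac{\alpha e^{\lambda_1\tau_n/4}}{\la\chi_\Gamma,\phi_1\ra},\qquad s_i=t_{n+1}-\frac{\tau_n}4-ih,\quad0\leq i<K.$$
Lemma \ref{lem-moment} gives $g_i\in F_\Lambda$ with
$$\Pi_\Lambda\big(g_i\bar\psi(s_i)\big)=\gamma p_i\Pi_\Lambda\chi_\Gamma,\qquad\sum_i\|g_i\|_\infty\lesssim e^{-2n^4}.$$
The intervals $(s_i,s_i+h)$ are disjoint and contained in $(t_n+\tau_n/2,t_{n+1})$. On each of them we use the control that Proposition \ref{prop-mu} associates with $g_i$, and we take $u=0$ on the rest of $(t_n+\tau_n/2,t_{n+1})$. The total cost is $\lesssim e^{-n^4}$.

By \eqref{simul} and the bound on $\sum_i\|g_i\|_\infty$, we have $\|\psi(s_i)-\bar\psi(s_i)\|\lesssim e^{-2n^4}$ for all $i$. Consequently,
$$\big\|\psi(s_i+h)-e^{h\Delta}\big(\psi(s_i)+g_i\bar\psi(s_i)\big)\big\|\lesssim e^{-4n^4}.$$
Up to an error $\lesssim e^{-4n^4}$, these controls therefore add to $\psi(t_{n+1})$ the vector
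$$\sum_ie^{(\tau_n/4+ih)\Delta}\big(g_i\bar\psi(s_i)\big).$$
Its projection onto $E_\Lambda$ is $\gamma e^{\tau_n\Delta/4}p(e^{h\Delta})\Pi_\Lambda\chi_\Gamma=\alpha\phi_1$. The remaining part has norm at most $Ce^{-\Lambda\tau_n/4}$.

\emph{Conclusion.} In all cases, $\|\psi(t_{n+1})-y_{n+1}\|\lesssim e^{-4n^4}$, so this distance is at most $\eps_{n+1}$ for large $n$. The costs are summable. For large $n$ we also have $t_n>T_*(\psi_0)$, so $\RR_{t_n}(\psi_0)$ is dense. Lemma \ref{lem-glue} gives $\bar\psi(T)\in\RR_T(\psi_0)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-neg}}

The reachable states form the union, over $R\in\N^*$, of the sets
$$\mathcal K_R=\{P_u(T)\psi_0\ :\ R^{-1}\leq T\leq R,\ \|\psi_0\|\leq R,\ \|u\|_{L^p}\leq R\}.$$
We show that their Kolmogorov widths decay faster than any power.

\begin{prop}\label{prop-width}
For all $R,\beta\geq1$ there exists $C>0$ such that, for every small $s>0$, the set $\mathcal K_R$ lies within distance $Cs^\beta$ of a subspace $W_s\subset X$ with $\dim W_s\leq s^{-d-1}$.
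\end{prop}

\begin{proof}
Let $\gamma=1-1/p>0$, $L=\lceil\beta/\gamma\rceil$ and $\delta=s^L$. Each element of $\mathcal K_R$ has the form $P_u(s)y$, where $\|y\|\leq C$ and $\int_I|u|\leq R|I|^\gamma$ for all intervals $I\subset(0,s)$. In the series \eqref{dyson} for $P_u(s)y$, the terms with $l>L$ contribute $O(s^\beta)$. In a term with $l\leq L$, consider the $l+1$ gaps $t_1,t_2-t_1,\dots,s-t_l$. The region where one of them is smaller than $\delta$ contributes $O(\delta^\gamma)=O(s^\beta)$. We may thus assume that all gaps lie in $[\delta,s]$.

For $t\in[\delta,s]$, choose $r=(3/2)^i\delta$, $i\in\N$, with $r\leq t<3r/2$. Since $\|\Delta^je^{r\Delta}\|\leq j!\,r^{-j}$, the $j$-th term of the series
$$e^{t\Delta}=\sum_{j\geq0}\frac{(t-r)^j}{j!}\Delta^je^{r\Delta}$$
has norm at most $2^{-j}$. Keeping the terms with $j\leq\beta\log_2(1/s)$, we see that $e^{t\Delta}$ is within $O(s^\beta)$ of the span of a fixed family $\mathcal S$ of $O(\log^2(1/s))$ operators.

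One of the gaps is at least $s/(L+1)$. Inserting $\Pi_\Lambda$ at that place, with $\Lambda=s^{-2}$, changes the product of operators by $O(e^{-1/((L+1)s)})$. We then replace the semigroups to the left of this place by their approximations. So the product, applied to $y$, is within $O(s^\beta)$ of
$$W_s=\sum_{l=0}^L\ \sum_{S_1,\dots,S_l\in\mathcal S}S_1BS_2B\cdots S_lB\,E_\Lambda.$$
This estimate survives integration in $t_1,\dots,t_l$. By \eqref{weyl}, $\dim W_s\leq Cs^{-d}\log^{2L}(1/s)\leq s^{-d-1}$ for small $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-neg}]
Suppose that $\mathcal K_R\cap X^m$ is dense in some nonempty open subset of $X^m$. Then there are $k\in\N^*$ and $r>0$ such that every $f\in X^\infty$ with $\|f\|_{X^k}\leq r$ is the difference of two points of the $X$-closure of $\mathcal K_R$. Such an $f$ is within $2Cs^\beta$ of $W_s$. Choose $f$ orthogonal to $W_s$, in the span of the first $1+\dim W_s$ eigenfunctions, with $\|f\|_{X^k}=r$. The corresponding eigenvalues are at most $Cs^{-2(d+1)/d}\leq Cs^{-4}$. Hence
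$$cs^{4k}\leq\|f\|\leq2Cs^\beta,$$
which is false for $\beta>4k$ and small $s$. So each $\mathcal K_R\cap X^m$ is nowhere dense in $X^m$.
\end{proof}

\section{Some explicit applications}\label{sec-appl}

\subsection{Star graph}

Let $M$ be a star with at least three edges of arbitrary lengths $L_j$, with Dirichlet conditions. Equal lengths, which produce multiple eigenvalues, are allowed. We parametrize each edge starting from its external vertex. Fix $0<\ell<\min_jL_j$, and let $\omega$ be the complement of the segments $[0,\ell]$ of all edges. Let $\mu$ be given by Theorem \ref{thm-traj}. Every datum that changes sign in $\omega$ can be steered to every eigensolution in any time.

For other data the minimal time can be positive or infinite. Take
$$\psi_0(x)=\sin(\pi x/\ell)+\beta\sin(2\pi x/\ell)$$
on the segment $[0,\ell]$ of the first edge, and $\psi_0=0$ elsewhere. This function changes sign exactly when $|\beta|>1/2$. At the end of that segment,
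$$\dn w(t)=\frac\pi\ell\Big(e^{-\pi^2t/\ell^2}-2\beta e^{-4\pi^2t/\ell^2}\Big).$$
If $\beta>1/2$, all nonzero free trajectories can be reached at time $T$ if and only if
$$T>\frac{\ell^2}{3\pi^2}\log(2\beta).$$
If $\beta<-1/2$, then $T_*(\psi_0)=+\infty$, because the negative part of $\psi_0$ disappears before it arrives in $\omega$.

\subsection{Tadpole graph}

On a circle of length $L_1$, Sturm's theorem prevents the number of sign changes from increasing. No multiplicative control can bring $\sin(2\pi x/L_1)$ close to $\sin(4\pi x/L_1)$. The same obstruction holds on an interval, so the branching assumption in our theorems is necessary.

Now attach to the circle a tail of any length $L_2>0$. Take $\omega=M$ and $\mu$ as in Proposition \ref{prop-mu}. Every nonzero datum orthogonal to $\phi_1$ changes sign. By Theorem \ref{thm-traj}, it can be steered exactly, in any time, to any nonzero multiple of any eigenfunction. This includes the eigenfunctions $(\sin(2k\pi x/L_1),0)$, for which the tail is a silent cell. The data in $\phi_1^\perp$ are precisely those left out by the semi-global results of \cite{cdu}.

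\subsection{Trigonometric potentials}

\begin{theorem}\label{thm-trig}
Consider one of the following systems with several inputs.
\begin{itemize}
\item[(a)] $M$ is a graph of type ($\mathcal G$), with the three potentials $\one_\Gamma$, $\one_\Gamma\cos(2\pi x/|\Gamma|)$ and $\one_\Gamma\sin(2\pi x/|\Gamma|)$ for each edge $\Gamma$.
\item[(b)] $M=\R^d/2\pi\mathbb Z^d$, $d\geq2$, with the potentials $1$, $\cos(k\cdot x)$ and $\sin(k\cdot x)$, where $k$ is $(1,\dots,1)$ or one of the first $d-1$ coordinate vectors.
\end{itemize}
Then, in any time $T>0$, step controls steer any sign-changing $\psi_0\in X$ arbitrarily close to any $\psi_1\in X$.
\end{theorem}

\begin{proof}
Step functions are dense in $L^1$, so by Theorem \ref{thm-approx} it suffices to show that the system is saturating on $M$. In case (b), it is proved in \cite[Section 3]{dpu} that $\psi\go{0}e^g\psi$ for smooth $\psi$ and $g$. For $\psi\in X$ we obtain $\psi\go{\delta}e^ge^{\delta\Delta}\psi$ and let $\delta\to0$. Bounded a.e.\ limits then give all $g\in L^\infty(M)$.

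In case (a) we adapt the argument of \cite{dn,dpu}. Let $\mathcal H$ be the set of $g\in L^\infty(M)$ such that $\psi\go{0}e^{cg}\psi$ for all $\psi\in X$ and $c\geq0$. It is a convex cone, closed under bounded a.e.\ convergence. By \eqref{impulse}, it contains the span of the potentials.

We claim that if $\xi$ is Lipschitz on $M$ and $\pm\xi\in\mathcal H$, then $(\partial_x\xi)^2\in\mathcal H$. Set $z_\delta(t)=e^{\xi/\sqrt\delta}e^{\delta t\Delta}e^{-\xi/\sqrt\delta}\psi$, so that $\psi\go{\delta}z_\delta(1)$. For $f$ in the form domain of $\Delta$,
$$\frac d{dt}\la z_\delta,f\ra=-\int_M\big(\sqrt\delta\,\partial_xz_\delta-z_\delta\partial_x\xi\big)\big(\sqrt\delta\,\partial_xf+f\partial_x\xi\big).$$
The energy estimate bounds $z_\delta$ in $L^\infty(0,1;X)$ and $\sqrt\delta\,\partial_xz_\delta$ in $L^2(0,1;X)$. The latter tends to zero as a distribution, hence weakly. Every weak limit of $z_\delta$ thus solves $\partial_tz=(\partial_x\xi)^2z$ with $z(0)=\psi$, and $z_\delta(1)\rightharpoonup e^{(\partial_x\xi)^2}\psi$. Since $e^{\tau\Delta}$ is compact, $\psi\go{\tau}e^{\tau\Delta}e^{(\partial_x\xi)^2}\psi$ for all $\tau>0$. Letting $\tau\to0$ proves the claim.

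Fix an edge $\Gamma$ and let $\theta=2\pi x/|\Gamma|$. Suppose that $\mathcal H$ contains the trigonometric polynomials in $\theta$ of degree at most $n\geq1$, extended by zero. Each one with mean zero has a primitive of the same kind that vanishes at both ends of $\Gamma$. By the claim, its square lies in $\mathcal H$. The identity
$$\big(\cos(n\theta+\alpha)+\cos\theta\big)^2+\big(\sin(n\theta+\alpha)-\sin\theta\big)^2=2+2\cos((n+1)\theta+\alpha),\qquad\alpha\in\R,$$
then shows that $\mathcal H$ contains those of degree $n+1$. By induction and closedness, $\mathcal H=L^\infty(M)$.
\end{proof}

Suppose that a system on a graph of type ($\mathcal G$) is locally controllable to an eigensolution with $L^2$ controls, as in the examples of \cite{cdu}. After adding the inputs in (a), it becomes controllable to that eigensolution from every sign-changing datum, in any time, still with $L^2$ controls.

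\appendix

\section{Appendix: Proof of Proposition \ref{prop-unc}}\label{app-unc}

Each cell is covered by finitely many sets diffeomorphic to $[0,1]^d$, and we work in these coordinates. If $y$ is close to $\psi_1$ in $C^{N+1}$, then $\|y\|_{C^{N+1}}\leq C$ and $\sum_{|\alpha|\leq N}|\partial^\alpha y|\geq c$ at every point, with constants independent of $y$.

Divide $[0,1]^d$ into cubes $Q$ of side $h$, where $1/h\in\N^*$. On $Q$, the function $y$ differs by $O(h^{N+1})$ from its Taylor polynomial of degree $N$ at the center. After rescaling $Q$ to the unit cube, this polynomial has a coefficient of modulus at least $ch^N$. All norms on polynomials of degree at most $N$ are equivalent. Hence, for $h\leq h_0$, the number $\beta_Q=|Q|^{-1/2}\|y\|_{L^2(Q)}$ satisfies
$$\beta_Q\geq ch^N,\qquad\|y\|_{L^\infty(Q)}\leq C\beta_Q.$$
Let $f_Q$ be the mean of $f$ on $Q$. Poincar\'e's inequality gives
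$$\beta_Q\|f_Q\|_{L^2(Q)}=\|yf_Q\|_{L^2(Q)}\leq\|yf\|_{L^2(Q)}+C\beta_Qh\|\nabla f\|_{L^2(Q)}.$$
Divide by $\beta_Q$, use Poincar\'e's inequality again, and sum the squares over all cubes and charts. We obtain
$$\|f\|\leq Ch^{-N}\|yf\|+Ch\|\nabla f\|.$$
For $f\in E_\Lambda$ we have $\|\nabla f\|\leq\sqrt\Lambda\|f\|$. Choosing $h\asymp\Lambda^{-1/2}$ with $h\leq h_0$ and $Ch\sqrt\Lambda\leq1/2$ ends the proof.\qed

\section{Appendix: Proof of Proposition \ref{prop-mu}}\label{app-mu}

We use three standard facts on a bounded sequence of operators $A_k$ and compact operators $K_1,K_2$. If $A_k\to A$ weakly, then $K_1A_kK_2\to K_1AK_2$ in norm. If $A_k\to A$ strongly, then $A_kK_2\to AK_2$ in norm. If $A_k^*\to A^*$ strongly, then $K_1A_k\to K_1A$ in norm.

\begin{lemma}\label{lem-weak}
If $\nu_k\to\nu$ weakly-$*$ in $L^\infty(M)$ and $u\in L^1(0,\tau)$, then $\|P_u^{\nu_k}(\tau)-P^\nu_u(\tau)\|\to0$.
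\end{lemma}

\begin{proof}
For $s,t>0$, we have $e^{s\Delta}\nu_ke^{t\Delta}\to e^{s\Delta}\nu e^{t\Delta}$ in norm. So each integrand in \eqref{dyson} converges in norm, and we conclude by dominated convergence.
\end{proof}

Let $\varrho$ be the distance to a fixed point of $M$. Since $|\nabla\varrho|=1$ a.e., the coarea formula and the Riemann--Lebesgue lemma show that $e^{ik\varrho}\to0$ weakly-$*$ as $|k|\to\infty$. Expanding the exponential in series, we deduce that for $b\in L^\infty(M)$
\begin{equation}\label{bessel}
e^{\pm b\cos(k\varrho)}\to I(b)\quad\text{weakly-}*,\qquad I(b):=\frac1{2\pi}\int_0^{2\pi}e^{b\cos\theta}d\theta.
\end{equation}
The function $I$ is an increasing homeomorphism from $[0,\infty)$ onto $[1,\infty)$, and $I(b)\geq1+b^2/4$.

The next lemma stores one multiplier in the potential. Its main feature is that the bound on the control does not depend on the duration $\tau$, the accuracy $\theta$ or the frequency $k$.

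\begin{lemma}\label{lem-pulse}
Let $0<\kappa\leq\kappa'$. There exists $C_0>0$ with the following property. Let $\nu,g\in C(\overline\omega)$, with $\kappa\leq\nu\leq\kappa'$ on $\overline\omega$ and $0<\|g\|_\infty\leq1$. Let $0<\epsilon\leq1$ and $\tau,\theta>0$. Then there is $a\in C(\overline\omega)$ with $\|a\|_\infty\leq\epsilon$ such that, for every large $k$, some step control $v$ vanishing near $t=0$ satisfies
$$\big\|P_v^{\nu+a\cos(k\varrho)}(\tau)-e^{\tau\Delta}e^g\big\|\leq\theta,\qquad\|v\|_{L^1(0,\tau)}\leq C_0\epsilon^{-1}\|g\|_\infty^{1/2}.$$
\end{lemma}

\begin{proof}
Let $r=\|g\|_\infty/\kappa$, so that $0\leq g+r\nu\leq(1+\kappa'/\kappa)\|g\|_\infty$. Define $0\leq b\in C(\overline\omega)$ by
$$I(b)^2=e^{g+r\nu}.$$
This identity also holds outside $\overline\omega$, where $b=g=\nu=0$. We have $\|b\|_\infty\leq C_1\|g\|_\infty^{1/2}$, with $C_1$ depending only on $\kappa$ and $\kappa'$. Set
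$$s=C_1\epsilon^{-1}\|g\|_\infty^{1/2},\qquad a=b/s,\qquad\nu_k=\nu+a\cos(k\varrho).$$
For $0<\eta<\delta<\tau/3$, take
$$v=\frac s\eta\one_{(\delta-\eta,\delta)}+\frac r\delta\one_{(\delta,2\delta)}-\frac s\eta\one_{(2\delta,2\delta+\eta)}.$$
Then $\|v\|_{L^1}=2s+r$ obeys the required bound, and
$$P_v^{\nu_k}(\tau)=e^{(\tau-2\delta-\eta)\Delta}\,e^{\eta\Delta+s\nu_k}\,e^{\delta\Delta-r\nu_k}\,e^{\eta\Delta-s\nu_k}\,e^{(\delta-\eta)\Delta}.$$
We take three successive limits in operator norm.

First let $\eta\to0$. By \eqref{impulse} and the compactness of $e^{\delta\Delta}$, the limit is
$$Q_{\delta,k}=e^{(\tau-2\delta)\Delta}\,e^{s\nu_k}\,e^{\delta\Delta-r\nu_k}\,e^{-s\nu_k}\,e^{\delta\Delta}.$$

Next let $k\to\infty$. By Lemma \ref{lem-weak}, the middle factor converges in norm to $e^{\delta\Delta-r\nu}$, which is the square of a compact operator. By \eqref{bessel}, $e^{\pm s\nu_k}\to e^{\pm s\nu}I(b)$ weakly. Each of these two factors stands between compact operators, so $Q_{\delta,k}$ converges to
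$$Q_\delta=e^{(\tau-2\delta)\Delta}\,\big[e^{s\nu}I(b)\,e^{\delta\Delta-r\nu}\,e^{-s\nu}I(b)\,e^{\delta\Delta}\big].$$

Finally let $\delta\to0$. By \eqref{impulse}, the adjoint of the bracket converges strongly to $I(b)^2e^{-r\nu}=e^g$. Hence $Q_\delta\to e^{\tau\Delta}e^g$.

It now suffices to fix $\delta$ small, to take any large $k$, and then to choose $\eta$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-mu}]
Let $\mu_0\in C(\overline\omega)$ be positive. Take $0<\kappa\leq\min\{1,\frac12\min_{\overline\omega}\mu_0\}$ and set $\kappa'=\|\mu_0\|_\infty+\kappa$. We construct a suitable $\mu$ with $\|\mu-\mu_0\|_\infty\leq\kappa$.

\emph{Step 1: the multipliers to be stored.} Let $\Lambda\in\N^*$ and $J=\dim F_\Lambda\leq C\Lambda^d$; we disregard the values of $\Lambda$ for which $J=0$. By Auerbach's lemma, $F_\Lambda$ has a basis $f_1,\dots,f_J$ with $\|f_j\|_\infty=1$ such that every $g=\sum_jc_jf_j$ satisfies $|c_j|\leq\|g\|_\infty$. Let $G_\Lambda$ be the list of the $4\Lambda J$ functions
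$$\pm2^{-l}f_j,\qquad1\leq l\leq2\Lambda,\quad1\leq j\leq J.$$
Write the lists $G_1,G_2,\dots$ one after the other as a sequence $g_1,g_2,\dots$. Let $\mathcal I_\Lambda$ be the set of indices coming from $G_\Lambda$. Given $g\in F_\Lambda$ with $\|g\|_\infty\leq1$, the binary expansions of the $|c_j|$ provide a set $S\subset\mathcal I_\Lambda$ such that $g_S:=\sum_{i\in S}g_i$ satisfies
\begin{equation}\label{binary}
\|g-g_S\|_\infty\leq J4^{-\Lambda},\qquad\sum_{i\in S}\|g_i\|_\infty^{1/2}\leq4J\|g\|_\infty^{1/2}.
\end{equation}
For $i\in\mathcal I_\Lambda$, set
$$\epsilon_i=\frac{\kappa}{2\Lambda^2|\mathcal I_\Lambda|},\qquad H_\Lambda=\exp\Big(|\mathcal I_\Lambda|+\kappa'C_0\sum_{j\in\mathcal I_\Lambda}\epsilon_j^{-1}\Big),\qquad\theta_i=\frac{e^{-\Lambda}}{|\mathcal I_\Lambda|H_\Lambda}.$$
Then $\sum_i\epsilon_i\leq\kappa$, and $\epsilon_i^{-1}\leq C\Lambda^{d+3}$ for $i\in\mathcal I_\Lambda$.

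\emph{Step 2: the potential.} We define inductively potentials $\mu_i$, times $\tau_i$ and step controls $v_i$ supported in $(0,\tau_i]$. At stage $i\in\mathcal I_\Lambda$, choose $0<\tau_i\leq e^{-\Lambda}$ such that $v_1,\dots,v_{i-1}$ vanish on $(0,\tau_i)$. Apply Lemma \ref{lem-pulse} to $\mu_{i-1},g_i,\epsilon_i,\tau_i,\theta_i/2$. This gives $\mu_i=\mu_{i-1}+a_i\cos(k_i\varrho)$ and $v_i$. By Lemma \ref{lem-weak}, we may take $k_i$ so large that, in addition,
$$\big\|P_{v_j}^{\mu_i}(\tau_j)-P_{v_j}^{\mu_{i-1}}(\tau_j)\big\|\leq2^{-i}\theta_j,\qquad\forall\,j<i.$$
Since $\|a_i\|_\infty\leq\epsilon_i$, the $\mu_i$ stay between $\kappa$ and $\kappa'$ on $\overline\omega$. They converge uniformly to some $\mu\in C(\overline\omega)$ with $\|\mu-\mu_0\|_\infty\leq\kappa$. For all $i$, we obtain
\begin{equation}\label{stored}
\|P^\mu_{v_i}(\tau_i)-e^{\tau_i\Delta}e^{g_i}\|\leq\theta_i,\qquad\|v_i\|_{L^1}\leq C_0\epsilon_i^{-1}\|g_i\|_\infty^{1/2}.
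\end{equation}

\emph{Step 3: adding the controls.} Let $\tau\geq e^{-\Lambda}$, and put $u_S=\sum_{i\in S}v_i$ for $S\subset\mathcal I_\Lambda$. Let $i=\max S$ and $S'=S\setminus\{i\}$. The control $u_{S'}$ vanishes on $(0,\tau_i)$. If $Q$ denotes its propagator from time $\tau_i$ to time $\tau$, then
$$P_{u_{S'}}(\tau)=Qe^{\tau_i\Delta},\qquad P_{u_S}(\tau)=QP_{v_i}(\tau_i),\qquad\|Q\|\leq e^{\kappa'\|u_{S'}\|_{L^1}}.$$
So \eqref{stored} gives $\|P_{u_S}(\tau)-P_{u_{S'}}(\tau)e^{g_i}\|\leq\|Q\|\theta_i$. Iterating, and using $\|e^{g_j}\|_\infty\leq e$, we find
$$\|P_{u_S}(\tau)-e^{\tau\Delta}e^{g_S}\|\leq H_\Lambda\sum_{i\in S}\theta_i\leq e^{-\Lambda}.$$
For the set $S$ of \eqref{binary}, we have $\|e^g-e^{g_S}\|_\infty\leq C\Lambda^d4^{-\Lambda}\leq Ce^{-\Lambda}$ and
$$\|u_S\|_{L^1}\leq C\Lambda^{d+3}\cdot4J\|g\|_\infty^{1/2}\leq C\Lambda^{2d+3}\|g\|_\infty^{1/2}.$$
This proves \eqref{simul}.
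\end{proof}

\end{document}
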